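\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs,enumitem,fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}[defi]{Remark}
\newtheorem{example}[defi]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\RelEnt}{\mathscr H}
\newcommand{\e}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Div}{div}

\title{A local FIR inequality and the Euler limit of non-attractive lattice gases beyond shocks in dimension $d\ge2$}
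\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Euler-scale hydrodynamic limit for all times, including after shocks have formed, for driven lattice gases in every dimension $d\ge2$. We assume neither attractiveness nor a gradient condition, and we add no artificial viscosity. The result covers all finite-range, non-degenerate exclusion dynamics that preserve the Bernoulli measures and whose flux is a uniformly convex function times a fixed vector. The density converges to the Kruzhkov solution, and the law stays close to local equilibrium in relative entropy. The proof localises the inequality connecting entropy, Fisher Information and the large-deviation rate functional, and applies it to the process conditioned on its own mesoscopic history. This gives a single entropy inequality for an anisotropic limit equation, and we show that this inequality implies all the others.
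\end{abstract}

\section{Introduction}

The relative entropy $\RelEnt(\mu|\nu)=\int\log(d\mu/d\nu)\,d\mu$ is a basic tool for reducing a Markov process with many degrees of freedom to a closed equation for a few. For jump processes, reversible or not, Hilder, Peletier, Sharma and Tse~\cite{HPST} connected it to a generalised Fisher Information and to the large-deviation rate functional. They used this \emph{FIR inequality} to coarse-grain a finite Markov chain by the scheme of~\cite{DLPS}, which consists of compactness, local equilibrium and identification of the limit. The scheme applies to approximate solutions as well as exact ones. They asked whether it extends beyond a fixed finite state space.

One of their motivations is Yau's use of relative entropy for hydrodynamic limits~\cite{Yau}. For a driven lattice gas on a torus of side $N$, observed for times of order $N$, the density is expected to follow the entropy solution of
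\begin{equation}\label{eq:CL}
\partial_tu+\Div F(u)=0,\qquad u|_{t=0}=u_0 .
\end{equation}
Yau's method proves this while $u$ is smooth, but~\eqref{eq:CL} typically develops shocks. Rezakhanlou~\cite{Rez} proved it for all times for a class of \emph{attractive} systems, that is, systems whose dynamics preserves the order of configurations. Attractiveness can be destroyed by arbitrarily small changes of the rates. The problem without it has remained open; see~\cite[Section 6]{Set} for a recent account. This leads to the following question.
\begin{center}
\emph{Does the entropy balance of a jump process, with no order structure, determine its Euler limit beyond shocks?}
\end{center}
We show that it does in every dimension $d\ge2$, under a convexity condition on $F$.

\subsection{Lattice gases and their flux}

Fix $d\ge2$ and $r\in\mathbb N$. Let $\T_N^d=(\Z/N\Z)^d$, $\T^d=(\R/\Z)^d$ and $B_r(x)=x+\{-r,\dots,r\}^d$. Let $c(\xi,\xi')\ge0$ be given for $\xi,\xi'\in\{0,1\}^{B_r(0)}$. For configurations $\eta,\eta'\in\{0,1\}^{\T_N^d}$ put $c_x(\eta,\eta')=c(\eta_{x+\cdot},\eta'_{x+\cdot})$ if they agree outside $B_r(x)$, and $c_x(\eta,\eta')=0$ otherwise. The lattice gas has generator
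\[
LG(\eta)=\sum_{x}\sum_{\eta'}c_x(\eta,\eta')\,[G(\eta')-G(\eta)] .
\]
Write $\nu_\rho$ for the Bernoulli product measure of density $\rho$, and $\nu=\nu_{1/2}$. The flux is the polynomial
\[
F(\rho)=\sum_{\xi,\xi'}\nu_\rho(\xi)\,c(\xi,\xi')\sum_{x\in B_r(0)}x\,(\xi'_x-\xi_x)\in\R^d .
\]
We make the following assumptions.
\begin{enumerate}[label=(L\arabic*)]
\item $c(\xi,\xi')=0$ unless $\xi\ne\xi'$ and the two patterns have the same number of particles.
\item If $\eta'\neq\eta$ arises from $\eta$ by exchanging two neighbouring sites, then $\sum_x[c_x(\eta,\eta')+c_x(\eta',\eta)]>0$.
\item The measure $\nu$, and hence every $\nu_\rho$, is invariant for all large $N$.
\item $F(\rho)=f(\rho)\,\theta$ for some $\theta\in\R^d\setminus\{0\}$ and some $f$ with $f''\neq0$ on $[0,1]$.
\end{enumerate}
The direction $\theta$ may be irrational. After permuting and reflecting the coordinates we may assume that $\theta=(1,\theta')$ with $|\theta'|_\infty\le1$, and that $f''>0$. Note that $F(0)=F(1)=0$.

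\begin{example}
Take a finite-range exclusion process with jump rates $p(\cdot)$ and drift $\sum_xxp(x)\ne0$. Add exchanges across each nearest-neighbour bond, at a positive, local, translation-covariant rate that does not depend on the two sites of the bond. Then (L1)--(L4) hold with $F(\rho)=\rho(1-\rho)\sum_xxp(x)$. If $p$ is nearest-neighbour and the exchange rate depends, however weakly, on a site not adjacent to the bond, then the criterion of~\cite{GS} shows that the process is not attractive.

The drive itself may also depend on the configuration. Let particles jump from $x$ to $x+e_i$ at the Katz--Lebowitz--Spohn rates~\cite{KLS} $p_i[1+b(1-\eta_{x-e_i}-\eta_{x+2e_i})]$, with $p_i>0$. Then $F_i(\rho)=p_i\,\rho(1-\rho)(1+b(1-2\rho))$, and (L1)--(L4) hold for $|b|<1/3$.
\end{example}

The thermodynamic entropy, the chemical potential, the compressibility and the entropy flux are
\[
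s(\rho)=\rho\log(2\rho)+(1-\rho)\log(2(1-\rho)),\qquad\lambda=s',\qquad\chi(\rho)=\rho(1-\rho),\qquad q(\rho)=\int_0^\rho\lambda f' .
\]
The functions $s,q,f$ are $\frac12$-H\"older on $[0,1]$, and $\lambda\sqrt\chi$ extends continuously to $[0,1]$. We write $s(\rho|b)=s(\rho)-s(b)-\lambda(b)(\rho-b)$. The convexity of $f$ gives
\begin{equation}\label{eq:Ups}
\begin{aligned}
\Upsilon(\rho,b)&:=(\rho-b)(q(\rho)-q(b))-(f(\rho)-f(b))(s(\rho)-s(b))\\
&=\frac12\int_b^\rho\!\!\int_b^\rho(f'(p)-f'(p'))(\lambda(p)-\lambda(p'))\,dp\,dp'\ \ge\ C^{-1}(\rho-b)^4 .
\end{aligned}
\end{equation}

\subsection{Main results}

Fix $T>0$. Let $\PP^N$ be the law of the lattice gas on $[0,TN]$, for some initial law. A path records each jump together with the site $x$ whose rate $c_x$ produced it.

\begin{defi}
A sequence of path laws $\QQ^N$ is an \emph{approximate solution} if $\RelEnt(\QQ^N|\PP^N)=o(N^d)$. It has \emph{initial profile} $u_0:\T^d\to[0,1]$ if, for some integers $n_N=o(\sqrt N)$, the average of $\eta(0)$ over $B_{n_N}(\lfloor N\,\cdot\rfloor)$ converges to $u_0$ in $L^1(\T^d)$, in $\QQ^N$-probability.
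\end{defi}

Product measures with slowly varying density have an initial profile, and deterministic initial configurations are allowed too. For continuous $\varrho:\T^d\to(0,1)$ let $\nu^N_\varrho$ be the product measure with densities $\varrho(x/N)$.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and assume (L1)--(L4). Let $u_0:\T^d\to[0,1]$ be measurable, and let $u$ be the Kruzhkov solution~\cite{Kru} of~\eqref{eq:CL}. For $\varphi\in C(\T^d)$ and $\kappa>0$ define the event
\[
\mathcal E_N=\Big\{\sup_{t\le T}\Big|N^{-d}\sum_x\varphi(x/N)\,\eta_x(Nt)-\int_{\T^d}\varphi\,u(t)\Big|>\kappa\Big\}.
\]
\begin{enumerate}[label=(\roman*)]
\item (Hydrodynamic limit) Every approximate solution with initial profile $u_0$ satisfies $\QQ^N(\mathcal E_N)\to0$. In particular, $\PP^N(\mathcal E_N)\to0$ if $\PP^N$ has initial profile $u_0$.
\item (Entropy distance) Let $\PP^N$ have initial profile $u_0$ and time marginals $\mu^N_t$. For every $t\in(0,T]$ and every continuous $\varrho:\T^d\to(0,1)$,
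\[
\lim_{N\to\infty}N^{-d}\,\RelEnt(\mu^N_{Nt}|\nu^N_\varrho)=\int_{\T^d}s(u(t)|\varrho).
\]
\item (Concentration) If in addition the initial configurations are deterministic, then $\limsup_NN^{-d}\log\PP^N(\mathcal E_N)<0$.
\end{enumerate}
\end{theorem}

The right-hand side in (ii) tends to zero when $\varrho$ suitably approximates $u(t)$. Thus the conclusion of Yau's method remains true after the shocks appear.

The proof uses a deterministic result of independent interest. Write points of $\R\times\R\times\R^{d-1}$ as $z=(t,a,y)$. The variable $a$ will measure distance along the drive in units of $N$, and $y$ distance across the drive in units of $\sqrt N$.

\begin{defi}
Let $O\subset\R^{1+d}$ be open. A pair $v:O\to[0,1]$, $\zeta:O\to\R^{d-1}$ is a \emph{thermodynamic solution} if
\[
\Xi:=|\zeta|^2+|\nabla_y\sqrt v|^2+|\nabla_y\sqrt{1-v}|^2\in L^1_\loc(O)
\]
and, with $j=\sqrt{\chi(v)}\,\zeta$ and $G=(\lambda\sqrt\chi)(v)\,\zeta$, we have in the sense of distributions
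\begin{equation}\label{eq:thermo}
\partial_tv+\partial_af(v)+\Div_yj=0,\qquad\partial_ts(v)+\partial_aq(v)+\Div_yG=:-\mm\le0 .
\end{equation}
\end{defi}

\begin{theorem}\label{thm:PDE}
Let $f$ be smooth with $f''>0$ on $[0,1]$. Every thermodynamic solution satisfies
\begin{equation}\label{eq:all}
\Pi_S:=\partial_tS(v)+\partial_aQ(v)+\Div_y(S'(v)j)\le0
\end{equation}
for every convex $S\in C^2([0,1])$, where $Q'=S'f'$.
\end{theorem}

No relation between $j$ and $\nabla_yv$ is assumed. For this reason we never have to identify a diffusion coefficient for the lattice gas.

\begin{rem}[The role of (L4)]\label{rem:L4}
If the values of $F''$ do not lie on a single ray, then some component $n\cdot F$ changes convexity. In that case~\eqref{eq:CL} has planar shocks that satisfy the inequality for $s$ but are not Kruzhkov solutions~\cite{LeF}. If the values do lie on a ray, then $F=f\theta$ with $f$ convex, because $F(0)=F(1)=0$. Up to the non-vanishing of $f''$, condition (L4) therefore describes all fluxes for which the second law alone selects the solution.
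\end{rem}

\subsection{The coarse-graining strategy}

The process dissipates only one entropy. This entropy is a function of the law, whereas the density field is a function of the configuration. We connect the two by conditioning on the particle numbers in a mesoscopic space-time grid. The conditioned laws have an essentially deterministic density. On average they are still approximate solutions, so the FIR inequality applies to them.

The Fisher Information controls oscillations of the density only up to distances $o(\sqrt N)$. Along the drive, a local entropy balance and~\eqref{eq:Ups} extend this control to distances $o(N)$. Across the drive there is no nonlinearity to exploit, so we pass to the limit in windows of size $N\times\sqrt N\times\dots\times\sqrt N$. This requires the entropy flux through the sides of a window up to an error $o(N^{-1/2})$ per site. We show that, to this precision, it is the chemical potential times the particle flux.

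The limit is a thermodynamic solution. Theorem~\ref{thm:PDE} supplies the remaining entropy inequalities, and averaging over the position of the window removes the unknown current $j$.

\subsection{Comparison with other work}

\begin{enumerate}
\item \textit{Work on the FIR inequality.} Versions of the inequality of~\cite{HPST} in terms of fluxes appear in~\cite{PR,PRS}, and Lemma~\ref{lem:FIR} below is of this known type. Quantitative coarse-graining of finite chains is developed in~\cite{HS,HMS}. Here the state space grows with $N$, and the inequality has to be localised in space.
\item \textit{Work on Euler limits with shocks.} Attractive systems are treated in~\cite{Rez} in all dimensions and in~\cite{BGRS} in one dimension, with no convexity assumption. Kosygina~\cite{Kos} proved convergence of the specific entropy for the totally asymmetric exclusion process. Fritz~\cite{Fri} and Fritz and T\'oth~\cite{FT} replace attractiveness by compensated compactness. They work in one dimension and speed up the symmetric part of the dynamics; in~\cite{FT} the factor is much larger than $\sqrt N$. To our knowledge, Theorem~\ref{thm:main} is the first result beyond shocks for a general class of fixed, non-attractive dynamics in $d\ge2$.
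\item \textit{Microscopic tools.} Entropy balances for spatial marginals were used by Jensen~\cite{Jen} and Varadhan~\cite{Var04} for the totally asymmetric exclusion process. The long-range exchanges in Lemma~\ref{lem:LE} come from the two-block estimate~\cite{GPV}. Lemma~\ref{lem:split} is related to the loop decomposition of mean-zero exclusion~\cite{Var95}.
\item \textit{Work on conservation laws.} Without the variable $y$, Theorem~\ref{thm:PDE} is the single-entropy theorem of Panov~\cite{Pan} and of De Lellis, Otto and Westdickenberg~\cite{DOW04}, which we apply to blow-ups. The interaction identity behind Lemmas~\ref{lem:osc} and~\ref{lem:tight} is a form of the div-curl lemma~\cite{Tar}; it is associated with Varadhan and was used for regularity in~\cite{GP}. Our blow-up arguments follow ideas of~\cite{DOW03,Vas}, and the commutator in Section~\ref{sec:proofPDE} is a higher-order variant of the one in~\cite{CET}. The last step uses DiPerna's measure-valued solutions~\cite{DiP}.
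\end{enumerate}

\subsection{Outline of the article}

Section~\ref{sec:FIR} proves the local FIR inequality. Section~\ref{sec:PDE} proves Theorem~\ref{thm:PDE} and can be read independently. Section~\ref{sec:CG} combines the two to prove Theorem~\ref{thm:main}, and Section~\ref{sec:disc} discusses what remains open. Appendix~\ref{app} recalls the one-dimensional single-entropy argument. Constants $C$ do not depend on $N$, and $N$ is always large.

\section{A local FIR inequality}\label{sec:FIR}

\subsection{The global identity}

For functions of pairs $(\eta,\eta')$ we write $\ip AY=\sum_{\eta,\eta'}A(\eta,\eta')Y(\eta,\eta')$, and $\nabla G(\eta,\eta')=G(\eta')-G(\eta)$. Let $\QQ$ be a path law with $\RelEnt(\QQ|\PP^N)<\infty$ and time marginals $\mu_t$. Let $K_x(t;\eta,\eta')\,dt$ be the expected number of jumps $\eta\to\eta'$ produced by $x$ during $dt$. This density exists because $\QQ\ll\PP^N$, and
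\[
\frac d{dt}\mu_t(G)=\sum_x\ip{K_x}{\nabla G}.
\]
We usually omit $t$. With $\Phi(p|p')=p\log(p/p')-p+p'\ge(\sqrt p-\sqrt{p'})^2$, define the forward and backward costs
\[
i_x=\sum_{\eta,\eta'}\Phi\big(K_x(\eta,\eta')\,\big|\,c_x(\eta,\eta')\mu(\eta)\big),\qquad
i^*_x=\sum_{\eta,\eta'}\Phi\big(K_x(\eta,\eta')\,\big|\,c_x(\eta,\eta')\mu(\eta')\big),\qquad\sigma_x=i_x+i^*_x .
\]
We will use the elementary relations
\begin{equation}\label{eq:elem}
p\log\frac{p''}{p'}=\Phi(p|p')-\Phi(p|p'')+p''-p',\qquad pb\le\Phi(p|p')+p'(e^b-1).
\end{equation}

Let $R\ge r$ be the constant of Lemma~\ref{lem:split} below; it depends only on the rates. Let $M_x$ be the set of pairs $\eta\ne\eta'$ that agree outside $B_R(x)$ and have the same number of particles. For a field $g$ put $\hat g_x=\sum_{x'\in B_{2R}(x)}g_{x'}$. For a set of sites $\Lambda$, regard the marginal $\mu_\Lambda$ as a function of $\eta$, and define
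\[
H_\Lambda=\RelEnt(\mu_\Lambda|\nu_\Lambda),\qquad X_\Lambda=\nabla\log\mu_\Lambda,\qquad n_\Lambda=\sum_{x\in\Lambda}\eta_x,\qquad m(\eta,\eta')=\min\{\mu(\eta),\mu(\eta')\}.
\]
Pairs with $m=0$ are omitted from all sums containing $X_\Lambda$. We have
\begin{equation}\label{eq:exp}
\sum_{M_x}m\,e^{|X_\Lambda|}\le C .
\end{equation}
Indeed, $me^{X_\Lambda}\le\mu(\eta)\mu_\Lambda(\eta')/\mu_\Lambda(\eta)$. Once the pattern of $\eta'$ in $B_R(x)$ is fixed, the sum of this over $\eta$ is at most $2^{|B_R(x)|}$. The term $me^{-X_\Lambda}$ is treated by symmetry.

\begin{lem}\label{lem:FIR}
We have $\int_0^{TN}\sum_xi_x\,dt\le\RelEnt(\QQ|\PP^N)$ and
\begin{equation}\label{eq:FIR}
\RelEnt(\mu_{TN}|\nu)+\int_0^{TN}\sum_xi_x^*\,dt=\RelEnt(\mu_0|\nu)+\int_0^{TN}\sum_xi_x\,dt .
\end{equation}
Each $H_\Lambda$ is absolutely continuous in time, with $\dot H_\Lambda=\sum_x\ip{K_x}{X_\Lambda}$.
\end{lem}

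\begin{proof}
For bounded measurable $\phi_x(t;\eta,\eta')$, the variable $\exp(\sum_{\text{jumps}}\phi-\int\sum_{x,\eta'}c_x(e^{\phi_x}-1)\,dt)$ has mean one under $\PP^N$. The entropy inequality gives
\[
\int\sum_{x,\eta,\eta'}\big[K_x\phi_x-\mu(\eta)c_x(e^{\phi_x}-1)\big]dt\le\RelEnt(\QQ|\PP^N).
\]
The choice $\phi=1$ shows that $K$ is integrable, and the supremum over $\phi$ gives the first claim.

At almost every time at which $\mu_t(\eta)=0$, the derivative of $\mu_t(\eta)$ vanishes and no flux leaves $\eta$, so none enters. Thus $K_x=0$ where $m=0$. The derivative of $\sum_\eta(\mu+b)\log(\mu+b)$ is $\sum_x\ip{K_x}{\nabla\log(\mu+b)}$. As $b\downarrow0$, the positive and negative parts of $\nabla\log(\mu+b)$ increase to those of $\nabla\log\mu$. The positive part is integrable against $K_x$ by~\eqref{eq:elem}, so we can pass to the limit. The identity in~\eqref{eq:elem} then gives~\eqref{eq:FIR}, because $\sum_x\ip{c_x}{\nabla\mu}=0$ by (L3).

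Finally, $\ip{K_x}{|X_\Lambda|}\le\sigma_x+C$ by~\eqref{eq:elem} and~\eqref{eq:exp}. The same regularisation and dominated convergence give the formula for $\dot H_\Lambda$.
\end{proof}

For $p\in(0,1)$, minimising $\sum_x[(p^{-1}-1)i_x+i_x^*]$ over $K$ gives the generalised Fisher Information of~\cite{HPST} with parameter $p$. So~\eqref{eq:FIR} contains the FIR inequality relative to $\nu$. For $p=\frac12$ the local statement is $\ip{c_x}{(\nabla\sqrt\mu)^2}\le\sigma_x$. Any pair in $M_x$ is joined by a bounded number of nearest-neighbour exchanges in $B_R(x)$. Hence (L2) gives
\begin{equation}\label{eq:Dir}
\sum_{M_x}(\nabla\sqrt\mu)^2\le C\hat\sigma_x .
\end{equation}

\subsection{Conditioning and local equilibrium}

From now on $\QQ^N$ is an approximate solution. Put $\ell=\lceil N^{2/5}\rceil$ and $\tau=N^{3/10}$. Partition $\T^d_N$ into rectangular \emph{cells} with sides between $\ell$ and $2\ell$. Let $Z$ list the particle numbers of all cells at all times in $\tau\mathbb N_0\cap[0,TN]$, and let $p_\omega=\QQ^N(Z=\omega)$. Since $d\ge2$,
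\begin{equation}\label{eq:cond}
\sum_\omega p_\omega\RelEnt\big(\QQ^N(\cdot|Z=\omega)\,\big|\,\PP^N\big)=\RelEnt(\QQ^N|\PP^N)-\sum_\omega p_\omega\log p_\omega\le o(N^d)+\frac{CN^{d+1}\log N}{\ell^d\tau}=o(N^d).
\end{equation}
\emph{All the objects $\mu,K,i,\sigma,H_\Lambda,\dots$ now refer to the conditioned law $\QQ^N(\cdot|Z=\omega)$.} We set $\rho_x=\mu(\eta_x)$. For a field $g_x(\omega,t)$ on the torus let
\[
\Av g=\sum_\omega p_\omega\,\frac1{TN^{d+1}}\int_0^{TN}\sum_xg_x(\omega,t)\,dt .
\]
A field $\e\ge0$ is \emph{negligible} if $\Av\e\to0$ as $N\to\infty$. Since $\RelEnt(\cdot|\nu)\le N^d\log2$, Lemma~\ref{lem:FIR} and~\eqref{eq:cond} give
\begin{equation}\label{eq:apriori}
N\Av i\to0,\qquad N\Av\sigma\le C .
\end{equation}

A cell is \emph{near} $x$ if it lies within distance $10d\ell$ of $x$. A set of sites $A\not\ni x$ is \emph{admissible} for $x$ if it is disjoint from some cell near $x$. Write $\bar\eta_\Delta$ for the density in the cell $\Delta$.

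\begin{lem}\label{lem:LE}
There is a field $\delta\ge\sqrt{\hat\sigma}$ with $\Av\delta\le CN^{-1/10}$ such that, for every cell $\Delta$ near $x$ and every set $A$ admissible for $x$,
\begin{equation}\label{eq:LE}
\mu\big(|\bar\eta_\Delta-\rho_x|\big)\le\delta_x,\qquad\mu\big(|\mu(\eta_x|\eta_A)-\rho_x|\big)\le\delta_x,\qquad|H_{A\cup\{x\}}-H_A-s(\rho_x)|\le C\sqrt{\delta_x}.
\end{equation}
\end{lem}

\begin{proof}
Let $\mu^{xx'}$ be the image of $\mu$ under the exchange of the sites $x$ and $x'$. Put
\[
d_{x,\Delta}=\frac1{|\Delta|}\sum_{x'\in\Delta}\|\mu^{xx'}-\mu\|_1+\mu\big(|\bar\eta_\Delta-\mu(\bar\eta_\Delta)|\big),\qquad\delta_x=\sqrt{\hat\sigma_x}+2\sum_{\Delta\text{ near }x}d_{x,\Delta}.
\]
If $|G|\le1$ and $G$ depends neither on $x$ nor on $\Delta$, then $|\mu(G\,(\eta_x-\mu(\bar\eta_\Delta)))|\le d_{x,\Delta}$. Taking $G=1$, and then a general function of $\eta_A$, gives the first two bounds. The third follows from $H_{A\cup\{x\}}-H_A=\mu(s(\mu(\eta_x|\eta_A)))$.

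It remains to bound $\Av\delta$. The exchange of $x$ and $x'$ is a product of nearest-neighbour exchanges along a shortest path, with each bond used at most twice. Exchanges act isometrically on $\ell^2$. Hence by~\eqref{eq:Dir},
\[
\|\mu^{xx'}-\mu\|_1\le2\big\|\sqrt{\mu^{xx'}}-\sqrt\mu\big\|_2\le C\sum_{x''\in\text{path}}\sqrt{\hat\sigma_{x''}} .
\]
With translation-covariant paths, this contributes at most $C\ell/\sqrt N$ to $\Av\delta$.

Under the conditioned law, $\bar\eta_\Delta$ is deterministic at the grid times. Between them it changes only through jumps produced within distance $r$ of the boundary of $\Delta$, and each of these changes it by at most $C\ell^{-d}$. Since $\|K_x\|_1\le C+i_x$ by~\eqref{eq:elem}, the second term of $d_{x,\Delta}$ contributes at most $C\tau/\ell+C\tau\Av i$.
\end{proof}

We record some consequences. By~\eqref{eq:Dir},
\begin{equation}\label{eq:loc}
\max_{x'\in B_R(x)}|\rho_{x'}-\rho_x|+\sum_{M_x}|m(\eta,\eta')-\mu(\eta)|\le C\delta_x,\qquad\sum_{M_x}m\le C(\chi(\rho_x)+\delta_x).
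\end{equation}
The last bound holds because no pair in $M_x$ is empty or full on $B_R(x)$. Next let $W\subset B_R(x)$ and $A$ be disjoint, and suppose that $(A\cup W)\setminus\{x'\}$ is admissible for each $x'\in W$. Revealing the sites of $W$ one at a time gives
\begin{equation}\label{eq:prod}
\mu\big(\|\mu(\eta_W=\cdot\,|\eta_A)-\nu_{\rho_x}(\eta_W=\cdot)\|_1\big)\le C\hat\delta_x .
\end{equation}

\subsection{Splitting the rates}

Label the sites of $\Z^d$ by
\[
[k,l]=(k,\,l+\lfloor k\theta'\rfloor),\qquad k\in\Z,\quad l\in\Z^{d-1}.
\]
This labelling is a bi-Lipschitz bijection. The sites with a given $l$ form a \emph{line}, which follows the direction $\theta$. For $x=[k,l]$ let $x^\pm=[k\pm1,l]$.

A \emph{flow} on a finite set $W\subset\Z^d$ is a real function $A(\xi,\xi')$ of pairs of distinct patterns on $W$ with equal particle number. We extend it to configurations in the same way as $c$. Its divergence is $\Div A(\eta)=\sum_{\eta'}[A(\eta,\eta')-A(\eta',\eta)]$, so that $\ip A{\nabla G}=-\sum_\eta G\Div A$. The next lemma shows that, up to local cycles and terms that cancel in pairs, the rates act along lines.

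\begin{lem}\label{lem:split}
There are $R\ge r$ and uniformly bounded flows $\beta_x,\gamma_x,\alpha_{x,x'}$ on subsets of $B_R(x)$ such that
\begin{equation}\label{eq:split}
c_x=\beta_x+\gamma_x+\sum_{x'\in B_R(x)}\alpha_{x,x'},\qquad\Div\gamma_x=0,\qquad\alpha_{x,x'}=-\alpha_{x',x}.
\end{equation}
They are covariant under translations of $l$. The flow $\beta_x$ lives on a segment of the line through $x$, and is also covariant under translations of $k$. Its mean current along the line under $\nu_\rho$ is $f(\rho)$. Moreover $\Div\beta_x=w_x-w_{x^-}$, where $w_x$ is a bounded function of the sites in $B_R(x)$ and
\begin{equation}\label{eq:w}
\nu_\rho(w_x)=q(\rho)-\lambda(\rho)f(\rho).
\end{equation}
\end{lem}

\begin{proof}
Call a function $g$ of the sites in $W$ \emph{neutral} if $\nu_\rho(g)=0$ for all $\rho$. Such a function sums to zero over the patterns with any given particle number $n$. It is therefore the divergence of the flow $A[g](\xi,\xi')=g(\xi)/\binom{|W|}n$.

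By (L3), $\sum_x\Div c_x=0$ on all large tori. Expand $\Div c_0$ in the monomials $\prod_{x\in W}\eta_x$. The constant term vanishes, and the coefficients in each translation class sum to zero. Telescoping gives
\[
\Div c_x=\sum_{i=1}^d(w^i_x-w^i_{x-e_i}),
\]
where $w^i_x$ is the translate to $x$ of a local function that vanishes on the empty configuration. Let $\psi_i(\rho)=\nu_\rho(w^i_0)$, and let $P_i=\sum_xx_i(\eta_x-\rho)$, summed over a large cube. Since $\sum_x\nu_\rho(w^i_0(\eta_x-\rho))=\chi\psi_i'$, we find
\begin{equation}\label{eq:psi}
F_i(\rho)=-\nu_\rho(P_i\Div c_0)=-\chi(\rho)\psi_i'(\rho).
\end{equation}
Thus $\psi_i=\theta_i\psi$, where $\psi=\psi_1=-\int_0^\rho f/\chi=q-\lambda f$ is a polynomial. Define $w_{[k,l]}$ by replacing each power $\rho^n$ in $\psi$ by $\eta_{[k,l]}\cdots\eta_{[k+n-1,l]}$. Put $\beta_x=A[w_x-w_{x^-}]$, on a segment of fixed length. Then~\eqref{eq:w} holds. The calculation~\eqref{eq:psi}, carried out on the line, shows that $\beta$ has mean current $-\chi\psi'=f$.

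Let the oriented edge $(x,x+e_i)$ carry the function $w^i_x$ and the edge $(x,x^+)$ the function $-w_x$, with opposite signs on reversed edges. Denote the total on $(x,x')$ by $g_{x,x'}$. Then
\begin{equation}\label{eq:g}
\Div(c_x-\beta_x)=\sum_{x'}g_{x,x'},\qquad\nu_\rho(g_{x,x'})=\psi(\rho)\,b(x,x'),
\end{equation}
where the antisymmetric edge field $b$ puts $\theta_i$ on $(x,x+e_i)$ and $-1$ on $(x,x^+)$.

We claim that $b$ is a sum of lattice cycles with bounded lengths, coefficients and overlap. Up to such cycles, replace each edge $(x,x^+)$ by a path within the slice $\{x_1=k\}$ followed by one step $e_1$, using translates of the same path throughout the slice. The resulting field vanishes on the edges in direction $e_1$. On the edges in direction $e_i$, $i\ge2$, of slice $k$ it equals $\{(k+1)\theta_i\}-\{k\theta_i\}$, where braces denote fractional parts. This is the sum of the $(1,i)$-plaquettes between the slices $k-1$ and $k$, suitably oriented, with coefficients $\{k\theta_i\}$. The claim follows.

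For each of these cycles choose a vertex $x''$, and subtract its coefficient times $w_{x''}$ from $g$ along each of its edges. The first identity in~\eqref{eq:g} is unchanged, and every $g_{x,x'}$ is now neutral. Put $\alpha_{x,x'}=A[g_{x,x'}]$, using the same set $W$ for $(x,x')$ and $(x',x)$. Define $\gamma_x$ by~\eqref{eq:split}. All choices can be made covariantly in $l$.
\end{proof}

\subsection{The entropy balance of a box}

A \emph{box} is a set $\Lambda=\{[k,l]:k_1<k\le k_2,\ l\in\Lambda'\}$, where $\Lambda'\subset\Z^{d-1}$ is a cube and all side lengths lie between $N^{1/4}$ and $N/4$. We extend configurations and fields periodically to $\Z^d$. The $N/8$-neighbourhood of a box embeds in the torus, and we identify it with its image. Let $\partial\Lambda$ be the set of $x$ for which $B_{2R}(x)$ meets both $\Lambda$ and its complement.

A box consists of the lattice points of a convex set. Consequently, every subset of $\Lambda\setminus\{x\}$ is admissible for $x$ when $x$ is within bounded distance of the complement of $\Lambda$.

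Let $\underline m_x(\eta)$ be the minimum of $\mu$ over $\eta$ and all $\eta'$ with $(\eta,\eta')\in M_x$. On $M_x$ define the remainder
\[
V_x=(K_x-c_xm)+\gamma_x(m-\underline m_x).
\]
Since $\underline m_x$ is constant along the pairs in $M_x$, the product $\gamma_x\underline m_x$ has zero divergence. Hence for every $G$,
\begin{equation}\label{eq:Ksplit}
\ip{K_x}{\nabla G}=\Big\langle V_x+\Big(\beta_x+\sum_{x'}\alpha_{x,x'}\Big)m,\ \nabla G\Big\rangle .
\end{equation}
Let $\lambda_N$ be $\lambda$ truncated at $\pm\log\log N$.

\begin{lem}\label{lem:V}
There is a negligible field $\e$ such that, for all $x$,
\begin{equation}\label{eq:V1}
\|V_x\|_1\le C\sqrt{\hat\sigma_x\chi(\rho_x)}+\frac{\e_x}{\sqrt N\log N}.
\end{equation}
Moreover, for every box $\Lambda$ and $x\in\partial\Lambda$, the function $Y=X_\Lambda-\lambda_N(\rho_x)\nabla n_\Lambda$ satisfies
\begin{equation}\label{eq:V2}
\sum_{M_x}mY^2\le\e_x,\qquad|\ip{V_x}Y|\le\frac{\e_x}{\sqrt N}.
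\end{equation}
\end{lem}

\begin{proof}
All sums run over $M_x$. Put $n=\log\log N$. By~\eqref{eq:exp}, $\sum mY^4\le Cn^4$ and $\sum me^{|Y|}\le(\log N)^C$.

We first bound $\sum mY^2$. It is always at most $Cn^2$, and the set where $\hat\delta_x>N^{-1/20}$ has frequency at most $CN^{-1/20}$. We may therefore assume $\hat\delta_x\le N^{-1/20}$. If $|\lambda(\rho_x)|>n$, then $\sum m\le Ce^{-n}$ by~\eqref{eq:loc}, so $\sum mY^2\le Cn^2e^{-n/2}$.

If $|\lambda(\rho_x)|\le n$, apply~\eqref{eq:prod} with $W=\Lambda\cap B_R(x)$ and $A=\Lambda\setminus W$. Outside an event of probability $CN^{-1/40}$, the conditional law of $\eta_W$ is within $N^{-1/40}$ of $\nu_{\rho_x}$. The latter gives each pattern a probability of at least $(\log N)^{-C}$, and its logarithmic gradient is $\lambda(\rho_x)\nabla n_\Lambda$. Thus $|Y|\le N^{-1/50}$ outside the event. The event itself contributes at most $Cn^2N^{-1/80}$, by Cauchy--Schwarz. This proves the first bound in~\eqref{eq:V2}, with a field that does not depend on $\Lambda$.

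Next, $0\le m-\underline m_x\le2\sqrt m\,(\sqrt m-\sqrt{\underline m_x})$, and $\sum(\sqrt m-\sqrt{\underline m_x})^2\le C\hat\sigma_x$ by~\eqref{eq:Dir}. For the other part of $V_x$ write $\Phi=\Phi(K_x|c_xm)$, so that $\sum\Phi\le\sigma_x$. Where $K_x\le4c_xm$ we have $|K_x-c_xm|\le3\sqrt{c_xm\Phi}$. Elsewhere $|K_x-c_xm|\le K_x\le4\Phi$, and~\eqref{eq:elem} with $p'=c_xm/N$ gives $K_x|Y|\le\Phi+K_x\log N+c_xme^{|Y|}/N$. Altogether,
\[
\|V_x\|_1\le C\Big(\hat\sigma_x\sum m\Big)^{1/2}+C\sigma_x,\qquad|\ip{V_x}Y|\le C\Big(\hat\sigma_x\sum mY^2\Big)^{1/2}+C\sigma_x\log N+\frac{(\log N)^C}N .
\]
The remaining claims follow from~\eqref{eq:apriori}, \eqref{eq:loc} and Cauchy--Schwarz for $\Av$.
\end{proof}

\begin{prop}[Local FIR inequality]\label{prop:local}
There is a negligible field $\e$ such that, for every box and almost every time,
\begin{align}
\frac d{dt}\mu(n_\Lambda)&=\sum_{l\in\Lambda'}\big[f(\rho_{[k_1,l]})-f(\rho_{[k_2,l]})\big]+\sum_{x\in\partial\Lambda}\ip{V_x}{\nabla n_\Lambda}+E_\Lambda,\label{eq:mass}\\
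\frac d{dt}H_\Lambda+I^*_\Lambda&=\sum_{l\in\Lambda'}\big[q(\rho_{[k_1,l]})-q(\rho_{[k_2,l]})\big]+\sum_{x\in\partial\Lambda}\lambda_N(\rho_x)\ip{V_x}{\nabla n_\Lambda}+I_\Lambda+E'_\Lambda,\label{eq:ent}
\end{align}
where $0\le I_\Lambda\le\sum_{x\in\Lambda}i_x$, $\ 0\le I_\Lambda^*\le\sum_{x\in\Lambda}i^*_x$, and
\[
|E_\Lambda|+|E'_\Lambda|\le\sum_{l\in\Lambda'}(\e_{[k_1,l]}+\e_{[k_2,l]})+\frac1{\sqrt N}\sum_{x\in\partial\Lambda}\e_x .
\]
\end{prop}

\begin{proof}
Write $X=X_\Lambda$ and $\Lambda^\circ=\{x:B_R(x)\subset\Lambda\}$.

\textbf{Step 1: the interior.} For $x\in\Lambda^\circ$, sum $K_x$ over the configuration outside $\Lambda$ and apply the identity in~\eqref{eq:elem}. By the log-sum inequality, the two resulting costs are at most $i_x$ and $i_x^*$. Lemma~\ref{lem:FIR} therefore gives
\begin{equation}\label{eq:step1}
\dot H_\Lambda=I_\Lambda-I_\Lambda^*+\sum_{x\in\Lambda^\circ}\ip{c_x}{\nabla\mu}+\sum_{x\notin\Lambda^\circ}\ip{K_x}X .
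\end{equation}
Only sites in $\partial\Lambda$ contribute to the last sum.

\textbf{Step 2: flows inside $\Lambda$.} We claim that a bounded flow $A$ on a subset of $\Lambda\cap B_R(x)$ satisfies
\begin{equation}\label{eq:inside}
|\ip A{\nabla\mu-mX}|\le C\hat\sigma_x .
\end{equation}
Group the pairs by their restrictions to $\Lambda$; the flow is constant on each group. In one group let $p\le p'$ be the two values of $\mu_\Lambda$. Let $\bar m$ and $D$ be the sums of $m$ and of $(\nabla\sqrt\mu)^2$ over the group. By Cauchy--Schwarz, $(\sqrt{p'}-\sqrt p)^2\le D$ and $0\le p-\bar m\le2\sqrt{pD}$. For $p>0$ we also have
\[
0\le p'-p-p\log(p'/p)\le2(\sqrt{p'}-\sqrt p)^2,\qquad\sqrt p\,\log(p'/p)\le2(\sqrt{p'}-\sqrt p).
\]
Hence $|p'-p-\bar m\log(p'/p)|\le6D$. If $p=0$, the corresponding term is $p'\le D$. Now~\eqref{eq:inside} follows from~\eqref{eq:Dir}.

\textbf{Step 3: the sides.} Insert~\eqref{eq:split} into the first sum of~\eqref{eq:step1}, and~\eqref{eq:Ksplit} into the second. The terms with $\gamma_x$ vanish. The terms with $\alpha_{x,x'}$ cancel, unless exactly one of $x,x'$ lies in $\Lambda^\circ$. In that case they combine to an expression of the form~\eqref{eq:inside}. By~\eqref{eq:V2}, we may replace $\ip{V_x}X$ by $\lambda_N(\rho_x)\ip{V_x}{\nabla n_\Lambda}$. By~\eqref{eq:inside}, we may replace $\ip{\beta_x}{mX}$ by $\ip{\beta_x}{\nabla\mu}$ whenever the segment of $\beta_x$ lies in $\Lambda$. Since $\sqrt N\hat\sigma$ is negligible, all these errors have the permitted size.

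\textbf{Step 4: the ends.} Only the flows $\beta_x$ on the lines $l\in\Lambda'$ remain. Fix such a line. For the segments contained in $\Lambda$, the terms $\ip{\beta_x}{\nabla\mu}=\mu(w_{x^-}-w_x)$ telescope. By~\eqref{eq:w} and~\eqref{eq:prod} with $A=\emptyset$, their sum is
\[
(q-\lambda f)(\rho_{[k_1,l]})-(q-\lambda f)(\rho_{[k_2,l]}),
\]
up to a negligible field evaluated at the two ends.

Boundedly many segments cross the end at $k_1$. For these, put $\rho=\rho_{[k_1,l]}$, and use~\eqref{eq:V2}, \eqref{eq:loc} and~\eqref{eq:prod} to replace $X$ by $\lambda_N(\rho)\nabla n_\Lambda$ and $m$ by $\nu_\rho(\eta)$. The errors are negligible, because $\lambda_N$ and its Lipschitz constant are $O(\log N)$. The sum of these terms becomes $\lambda_N(\rho)f(\rho)$. The other end gives the same expression with the opposite sign. Since $|f|\le C\chi$, we have $\lambda_Nf\to\lambda f$ uniformly, and~\eqref{eq:ent} follows.

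For~\eqref{eq:mass}, sum~\eqref{eq:Ksplit} with $G=n_\Lambda$. All terms with $\alpha$ cancel, and the segments crossing the ends are treated as above.
\end{proof}

\section{From one entropy to all entropies}\label{sec:PDE}

\subsection{Blow-ups}

Let $(v,\zeta)$ be a thermodynamic solution. Being a non-negative distribution, $\mm$ is a Radon measure. Put
\[
h\cdot(t,a,y)=(ht,ha,\sqrt h\,y),\qquad P_h(z)=z+h\cdot(-1,1)^{1+d},\qquad d_*=\frac{d+1}2 .
\]
The \emph{blow-up} $z'\mapsto(v,\sqrt h\,\zeta)(z+h\cdot z')$ is again a thermodynamic solution. Its measures $\mm$ and $\Xi\,dz$ are the pull-backs of the original ones multiplied by $h^{-d_*}$, and $\Pi_S$ scales in the same way.

The following one-dimensional result is essentially that of~\cite{Pan,DOW04}. Since $s'$ is unbounded, we include the proof in Appendix~\ref{app}.

\begin{lem}\label{lem:1D}
Let $O_2$ be $\R^2$ or $(0,\infty)\times\R$. Let $v:O_2\to[0,1]$ satisfy $\partial_tv+\partial_af(v)=0$ and $\partial_ts(v)+\partial_aq(v)\le0$. Then $\partial_tS(v)+\partial_aQ(v)\le0$ for all convex $S$. Moreover $v$ is constant in each of the following cases:
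\begin{enumerate}[label=(\alph*)]
\item $O_2=\R^2$ and $\partial_ts(v)+\partial_aq(v)=0$;
\item $O_2$ is the half-plane and $v$ is a weak solution with constant initial datum.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:blow}
Let $(v_n,\zeta_n)$ be thermodynamic solutions on domains exhausting $O_2\times\R^{d-1}$, with $\Xi_n\to0$ in $L^1_\loc$. Then a subsequence of $v_n$ converges in $L^1_\loc$ to a function of $(t,a)$ that satisfies the hypotheses of Lemma~\ref{lem:1D}.
\end{lem}

\begin{proof}
Let $U_n(t,a)$ be the average of $v_n$ against a fixed smooth, compactly supported probability density in $y$. By Poincar\'e's inequality, $v_n-U_n\to0$ in $L^2_\loc$. Averaging~\eqref{eq:thermo} shows that $\partial_tU_n+\partial_af(U_n)\to0$ in $H^{-1}_\loc$. It also shows that $\partial_ts(U_n)+\partial_aq(U_n)$ is the sum of a sequence tending to zero in $H^{-1}_\loc$ and of non-positive, locally bounded measures. This sum is bounded in $W^{-1,\infty}$, so it is precompact in $H^{-1}_\loc$ by Murat's lemma. The div-curl lemma~\cite{Tar} shows that a limiting Young measure $\pi$ of $U_n$ satisfies $\iint\Upsilon\,d\pi\,d\pi=0$ almost everywhere. By~\eqref{eq:Ups} it is a Dirac mass. The convergence is thus strong, and both relations pass to the limit.
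\end{proof}

Define the singular set
\[
\mathcal J=\Big\{z\in O:\ \limsup_{h\to0}h^{-d_*}(\mm+\Xi\,dz)(P_h(z))>0\Big\}.
\]

\begin{lem}\label{lem:dens}
The set $\mathcal J$ is Lebesgue-null. If $A\subset\mathcal J$ is Borel and $\vartheta\ge0$ is a Radon measure with $\vartheta(A)=0$, then $h^{-d_*}(\vartheta+\Xi\,dz)(P_h(z))\to0$ for $\mm$-almost every $z\in A$.
\end{lem}

\begin{proof}
Let $\vartheta'$ be a Radon measure, and let $A'\Subset O$ be a set on which $\limsup h^{-d_*}\vartheta'(P_h(z))>\kappa>0$. Fix an open set $O'$ with $A'\subset O'\Subset O$, and a small $h_0$. The sets $P_h$ are the balls of radius $\sqrt h$ of a metric. Vitali's covering lemma gives disjoint sets $P_{h_i}(z_i)\subset O'$ with $h_i<h_0$ such that
\[
A'\subset\bigcup_iP_{25h_i}(z_i),\qquad\Sigma:=\sum_ih_i^{d_*}\le\vartheta'(O')/\kappa .
\]
In particular $|A'|\le Ch_0\Sigma$. Taking $\vartheta'=\mm+\Xi\,dz$ and $h_0\to0$ proves the first claim.

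Take standard cut-offs equal to one on $P_{25h_i}(z_i)$ and supported in $P_{50h_i}(z_i)$. The maximum $\varphi$ of finitely many of them satisfies $\int(|\partial_t\varphi|+|\partial_a\varphi|+|\nabla_y\varphi|^2)\le C\Sigma$. Testing~\eqref{eq:thermo} with such functions gives $\mm(A')\le C(\Sigma+\sqrt\Sigma)$. Now take $\vartheta'=\vartheta+\Xi\,dz$ and $A'\subset A$. Then $\vartheta'(O')$ can be made arbitrarily small, so $\mm(A')=0$.
\end{proof}

\subsection{A quartic oscillation estimate}

Let $\osc_h(z)$ be the mean of $|v(z')-v(z'')|^4$ over $z',z''\in P_h(z)$.

\begin{lem}\label{lem:osc}
There is a constant $C=C(f,d)$ such that, for every compact $\mathcal K\subset O$,
\[
\limsup_{h\to0}\frac1h\int_{\mathcal K}\osc_h\,dz\le C\,\mm(\mathcal K\cap\mathcal J).
\]
\end{lem}

\begin{proof}
Fix $\varphi\in C_c^\infty(O;[0,1])$ equal to one near $\mathcal K$. Write $[g]$ for convolution in $y$ with a smooth even probability kernel, rescaled to have support in $\sqrt h\,(-1,1)^{d-1}$. Put $U=[v]$, and abbreviate $[f]=[f(v)]$, $[s]=[s(v)]$ and $[q]=[q(v)]$. For $0<k\le2h$ let
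\[
Dg(a)=g(a+k)-g(a),\qquad Ig(a)=\int_a^{a+k}g .
\]
All errors below are uniform in $k$.

\textbf{Step 1: an interaction identity.} With $M=IU$ and $H=I[s]$, the equations~\eqref{eq:thermo} give
\[
M_t=-D[f]-\Div_yI[j],\qquad H_t=-D[q]-\Div_yI[G]-I[\mm].
\]
Since $M_a=DU$ and $H_a=D[s]$, we obtain
\begin{equation}\label{eq:inter}
DU\,D[q]-D[f]\,D[s]=\partial_a(M_tH)-\partial_t(M_aH)+D[s]\Div_yI[j]-DU\Div_yI[G]-DU\,I[\mm].
\end{equation}
To justify this, first mollify in $(t,a)$ as well. By the first equation in~\eqref{eq:thermo}, integrals of $U$ over intervals in $a$ have versions that are continuous in all variables. The last term, tested with $\varphi$, is an integral of such quantities against $\mm$. The extra mollification can therefore be removed.

Test~\eqref{eq:inter} with $\varphi$. We have $|H|\le Ch$, while $M_t$ and $M_a$ tend to zero in $L^1_\loc$. The first two terms on the right thus contribute $o(h)$. In the next two terms we integrate by parts in $y$. The fields $I[j]$ and $I[G]$ are $O(h)$ in $L^2_\loc$. The functions $DU$, $D[s]$ and their $y$-gradients tend to zero in $L^2_\loc$, since $|\nabla_yv|^2+|\nabla_ys(v)|^2\le C\Xi$. So these terms are $o(h)$ too. The last term contributes at most $h\int\varphi\,\omega_h\,d\mm+o(h)$, where
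\[
\omega_h(t,a,y)=\sup_{0<k\le2h}\frac1h\Big|\int_a^{a+k}[U](t,a',y)\,da'-\int_{a-k}^a[U](t,a',y)\,da'\Big|\le2 .
\]

Let $z\notin\mathcal J$. By Lemmas~\ref{lem:blow} and~\ref{lem:1D}(a), every sequence of blow-ups at $z$ has a subsequence converging to a constant. The rescaled integrals in $\omega_h$ are equicontinuous in all variables, again by the first equation in~\eqref{eq:thermo}. Hence $\omega_h(z)\to0$. The last term of~\eqref{eq:inter} therefore contributes at most $2h\int_{\mathcal J}\varphi\,d\mm+o(h)$.

\textbf{Step 2: the left-hand side.} The functions $Cs\pm f$ and $Cs\pm q$ are convex for large $C$. Thus
\[
|[f]-f(U)|+|[q]-q(U)|\le C\big([s]-s(U)\big)=C\inf_b\,[s(v|b)].
\]
Apply the logarithmic Sobolev inequality on the cube $y+\sqrt h\,(-1,1)^{d-1}$ to $\sqrt v$ and $\sqrt{1-v}$. It bounds the right-hand side by $Ch$ times the mean of $\Xi$ over that cube. These means are locally equi-integrable. The factors $DU$, $Df(U)$ and $D[s]$ are bounded and tend to zero in measure. So the left-hand side of~\eqref{eq:inter} differs from $\Upsilon(U(a+k),U(a))$ by $o(h)$ in $L^1_\loc$. By~\eqref{eq:Ups},
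\begin{equation}\label{eq:DU}
\int\varphi\,|DU|^4\le Ch\int_{\mathcal J}\varphi\,d\mm+o(h).
\end{equation}

\textbf{Step 3: all directions.} We show that the right-hand side of~\eqref{eq:DU} bounds $\int|v(\cdot+z')-v|^4$ near $\mathcal K$, for all $z'\in P_{2h}(0)$. For a shift in $y$, the function $|v(\cdot+z')-v|^2/h$ is dominated by averages of translates of $C\Xi$, and hence is equi-integrable. The integral of the fourth power is therefore $o(h)$. In particular $\int|v-U|^4=o(h)$, and shifts in $a$ are controlled by~\eqref{eq:DU}.

For shifts in $t$, these two bounds allow us to replace $v$ by the mollification $\tilde U$ of $U$ in $a$ at scale $h$. By~\eqref{eq:thermo}, a time increment of $\tilde U$ is a sum $A_1+A_2$, coming from $\partial_a[f]$ and $\Div_y[j]$ respectively. Derivatives of the kernels have mean zero. Hence $\|A_1\|_4\le C\sup_k\|Dv\|_4$ and $\|A_2\|_2\le Ch\|\Div_y[j]\|_2=o(\sqrt h)$, with all norms taken near $\mathcal K$. The increment is at most one in absolute value, so its fourth power is at most $C(A_1^4+A_2^2)$.

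We conclude that $\limsup h^{-1}\int_{\mathcal K}\osc_h\le C\int_{\mathcal J}\varphi\,d\mm$. Let $\varphi$ decrease to the indicator of $\mathcal K$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:PDE}}\label{sec:proofPDE}

By approximation in $C^1$ we may assume that $S''\in C_c^\infty(0,1)$. Put $g=\chi S''\ge0$.

\textbf{Step 1: reduction to the singular set.} Near each value $b$ we approximate $S$ to second order by a combination of $1$, $v$ and $s(v)$. With $q(v|b)=q(v)-q(b)-\lambda(b)(f(v)-f(b))$, define
\begin{align*}
S_b&=S(b)+S'(b)(v-b)+g(b)\,s(v|b),\\
Q_b&=Q(b)+S'(b)(f(v)-f(b))+g(b)\,q(v|b),\\
G_b&=S'(b)j+g(b)\,(G-\lambda(b)j).
\end{align*}
For fixed $b$, \eqref{eq:thermo} gives $\partial_tS_b+\partial_aQ_b+\Div_yG_b=-g(b)\mm\le0$. Since $g\lambda'=S''$,
\[
\partial_b(S_b,Q_b,G_b)=g'(b)\,\big(s(v|b),\ q(v|b),\ G-\lambda(b)j\big).
\]
Let a bar denote convolution with a smooth probability kernel rescaled to $P_h(0)$. Convolve $(S_b,Q_b,G_b)$ at fixed $b$, and then set $b=\bar v(z)$. The resulting vector field converges to $(S(v),Q(v),S'(v)j)$ in $L^1_\loc$. By the chain rule its divergence is at most
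\begin{equation}\label{eq:comm}
g'(b)\Big\{\overline{s(v|b)}\,\partial_t\bar v+\overline{q(v|b)}\,\partial_a\bar v+(\bar G-\lambda(b)\bar j)\cdot\nabla_y\bar v\Big\}\Big|_{b=\bar v}.
\end{equation}
The last term tends to zero in $L^1_\loc$, because $g'(\bar v)(\bar G-\lambda(\bar v)\bar j)\to g'(v)(G-\lambda(v)j)=0$ in $L^2_\loc$.

For $b$ in the support of $g$ we have
\[
0\le s(v|b)\le C|v-b|^2,\qquad|q(v|b)-f'(b)s(v|b)|\le C|v-b|^3 .
\]
Moreover $\partial_t\bar v+f'(b)\partial_a\bar v=-\partial_a\overline{f(v)-f(b)-f'(b)(v-b)}-\Div_y\bar j$. At $b=\bar v$ this gives
\[
|\partial_t\bar v+f'(\bar v)\partial_a\bar v|\le Ch^{-1}\osc_h^{1/2}+|\Div_y\bar j|,\qquad\text{while}\qquad|\partial_a\bar v|\le Ch^{-1}\osc_h^{1/4}.
\]
The first two terms of~\eqref{eq:comm} are therefore together at most $Ch^{-1}\osc_h+Ch|\Div_y\bar j|^2$. The second summand tends to zero in $L^1_\loc$. Apply Lemma~\ref{lem:osc} to the superlevel sets of a non-negative test function. We obtain $\Pi_S\le C\,\mm|_{\mathcal J}$. In particular $\Pi_S$ is a Radon measure, and its positive part has a bounded density with respect to $\mm|_{\mathcal J}$.

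\textbf{Step 2: the singular set.} Suppose that this positive part is not zero. Then there are $\kappa>0$ and a Borel set $A\subset\mathcal J$ with $\mm(A)>0$ on which $\vartheta=(\Pi_S-\kappa\mm)^-$ vanishes. By Lemma~\ref{lem:dens} there is a point $z\in A$ with $h^{-d_*}(\vartheta+\Xi\,dz)(P_h(z))\to0$. Since $z\in\mathcal J$, there are $h_n\to0$ and $\kappa'>0$ with $h_n^{-d_*}\mm(P_{h_n}(z))\ge\kappa'$.

By Lemma~\ref{lem:blow}, a subsequence of the corresponding blow-ups converges to some $v_\infty(t,a)$. Rescale the inequality $\Pi_S\ge\kappa\mm-\vartheta$, and test it with a non-negative function that equals one on $P_1(0)$. In the limit, $\partial_tS(v_\infty)+\partial_aQ(v_\infty)$ takes a value of at least $\kappa\kappa'$ on this function. This contradicts Lemma~\ref{lem:1D}. \qed

\medskip
The same blow-ups show that initial data are attained strongly.

\begin{lem}\label{lem:trace}
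Let $(v,\zeta)$ be a thermodynamic solution on $(0,T)\times\R^d$, with $\Xi$ integrable on bounded sets. Suppose that the first equation in~\eqref{eq:thermo} holds weakly with an initial datum $v_0(a)\in[0,1]$. Then $h^{-1}\int_0^h\int_{\mathcal K}|v-v_0|\to0$ as $h\to0$, for every compact $\mathcal K\subset\R^d$.
\end{lem}

\begin{proof}
For fixed $n$, the function $(a,y)\mapsto h^{-d_*}\int_{P_{nh}(0,a,y)\cap\{t>0\}}\Xi$ tends to zero in $L^1_\loc$, by Fubini's theorem. Every sequence $h\to0$ thus has a subsequence along which it tends to zero for almost every $(a,y)$ and all $n$. If $a$ is also a Lebesgue point of $v_0$, then Lemmas~\ref{lem:blow} and~\ref{lem:1D}(b) show that the blow-ups at $(0,a,y)$ converge to the constant $v_0(a)$. Integrate this statement over $(a,y)$, and use the continuity of translations of $v_0$ in $L^1_\loc$.
\end{proof}

\section{Coarse-graining}\label{sec:CG}

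Let $\QQ^N$ be an approximate solution with initial profile $u_0$. We use the notation of Section~\ref{sec:FIR}. The transversal current of the remainder is
\[
J_x=\Big\langle V_x,\ \nabla\sum_{[k,l]\in B_R(x)}l\,\eta_{[k,l]}\Big\rangle\in\R^{d-1}.
\]
By conservation of particles, $|J_x|\le C\|V_x\|_1$. Truncate $J_x$ according to the first term in~\eqref{eq:V1}, and recall that $\lambda_N\sqrt\chi\to\lambda\sqrt\chi$ uniformly. We obtain vectors $\zeta_x$ and a negligible field $\e$ with
\begin{equation}\label{eq:zeta}
|\zeta_x|^2\le CN\hat\sigma_x,\qquad\big|\sqrt NJ_x-\sqrt{\chi(\rho_x)}\,\zeta_x\big|+\big|\lambda_N(\rho_x)\sqrt NJ_x-(\lambda\sqrt\chi)(\rho_x)\,\zeta_x\big|\le\e_x .
\end{equation}

Choose $\omega$ with law $(p_\omega)$, and independently choose $y_0$ uniformly in $[0,1)^{d-1}$. Write $\EE$ for the expectation over both. On $[0,T]\times\R^d$ define the random fields
\[
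(v^N,\zeta^N)(t,a,y)=(\rho_x,\zeta_x)(\omega,Nt),\qquad x=\big[\lfloor Na\rfloor,\ \lfloor Ny_0+\sqrt Ny\rfloor\big],
\]
and put $v_0(a)=u_0(a,y_0+a\theta')$. As $a$ runs through a unit interval, the site $x$ is uniformly distributed on the torus. So if any field $g\ge0$ is rescaled in this way, its expected integral over a bounded set is at most $C\Av g$. In particular $\zeta^N$ is bounded in mean square on bounded sets.

\subsection{Compactness}

\begin{lem}\label{lem:tight}
The laws of $v^N$ are tight in $L^1_\loc([0,T]\times\R^d)$. Almost surely, any limit $v$ has $\nabla_y\sqrt v$ and $\nabla_y\sqrt{1-v}$ square integrable on bounded sets.
\end{lem}

\begin{proof}
We show that, for compact $\mathcal K\subset(0,T)\times\R^d$,
\begin{equation}\label{eq:mod}
\lim_{\kappa\to0}\limsup_{N\to\infty}\sup_{|z'|\le\kappa}\EE\int_{\mathcal K}|v^N(\cdot+z')-v^N|=0 .
\end{equation}
This implies tightness, since $v^N$ is then close in mean to its mollifications, which lie in compact sets.

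\textb{Step 1: across the drive.} The Hellinger distance decreases under taking marginals. For neighbours $x,x'$, \eqref{eq:Dir} therefore gives
\[
(\sqrt{\rho_x}-\sqrt{\rho_{x'}})^2+(\sqrt{1-\rho_x}-\sqrt{1-\rho_{x'}})^2\le C\hat\sigma_x .
\]
By~\eqref{eq:apriori}, a shift by $y'$ changes $\sqrt{v^N}$ and $\sqrt{1-v^N}$ by at most $C(|y'|+N^{-1/2})$ in root mean square on bounded sets. This proves~\eqref{eq:mod} for such shifts. With Fatou's lemma it also gives the gradient bounds.

\textbf{Step 2: along the drive.} Fix a small $\kappa$ and an integer $n\in[\kappa N,3\kappa N]$, and put $n'=\lceil\sqrt{\kappa N}\rceil$. For given $l$, let $\Lambda_k$ be the box with $k_1=k$, $k_2=k+n$ and $\Lambda'=l+\{0,\dots,n'-1\}^{d-1}$. Set
\[
\mathsf M_k=\mu(n_{\Lambda_k})/|\Lambda'|,\qquad\mathsf H_k=H_{\Lambda_k}/|\Lambda'|,\qquad\rho=\rho_{[k,l]},\qquad\rho'=\rho_{[k+n,l]}.
\]
We claim that
\begin{equation}\label{eq:four}
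\begin{aligned}
\dot{\mathsf M}_k&\simeq f(\rho)-f(\rho'),&\qquad\mathsf M_k-\mathsf M_{k-1}&\simeq\rho'-\rho,\\
\dot{\mathsf H}_k&\simeq q(\rho)-q(\rho'),&\mathsf H_{k+1}-\mathsf H_k&\simeq s(\rho')-s(\rho).
\end{aligned}
\end{equation}
Here $\simeq$ means that the absolute error is at most $C\kappa^{1/4}+o(1)$, uniformly in $n$, when averaged over $\omega$, $t$, $l$ and a range of $k$ of length comparable to $N$.

By Step 1, the density varies over a cross-section by $O(\sqrt\kappa)$ in mean. Thus $f$, $q$ and $s$ vary by $O(\kappa^{1/4})$. The left column of~\eqref{eq:four} now follows from Proposition~\ref{prop:local}. Indeed, $(1+|\lambda_N(\rho_x)|)\|V_x\|_1$ has mean $O(N^{-1/2})$ by~\eqref{eq:V1}, and $|\partial\Lambda_k|/|\Lambda'|\le Cn/n'$. So the sides contribute $O(\sqrt\kappa)$. The costs $I_\Lambda$ and $I^*_\Lambda$ contribute $O(n/N)$ by~\eqref{eq:apriori}.

For the right column, build $\Lambda_{k+1}$ and $\Lambda_k$ from their intersection by adding the missing layer one site at a time. Each added site is next to the complement of the box, so the last bound in~\eqref{eq:LE} applies. This proves~\eqref{eq:four}. The two differences in the right column are also bounded by one in absolute value.

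Let $\varphi\in C^\infty_c(\R)$ be non-negative, and put $\varphi_k=\varphi(k/N)$. Summation by parts gives
\[
\frac d{dt}\sum_k\varphi_k\mathsf M_k(\mathsf H_{k+1}-\mathsf H_k)=\sum_k\Big[\varphi_k\dot{\mathsf M}_k(\mathsf H_{k+1}-\mathsf H_k)-(\varphi_k\mathsf M_k-\varphi_{k-1}\mathsf M_{k-1})\dot{\mathsf H}_k\Big].
\]
Integrate over $[0,TN]$, divide by $N^2$, and average over $\omega$ and $l$. Since $0\le\mathsf M_k\le n$, the left-hand side is $O(\kappa)$, and replacing $\varphi_{k-1}$ by $\varphi_k$ costs $O(\kappa)$. By~\eqref{eq:four}, the average of $\varphi_k\Upsilon(\rho,\rho')$ is then at most $C\kappa^{1/4}+o(1)$. By~\eqref{eq:Ups} the same holds for $\varphi_k|\rho-\rho'|^4$. Every shift of $k$ by at most $\kappa N+1$ is a difference of two such shifts $n$. This proves~\eqref{eq:mod} for shifts in $a$.

\textbf{Step 3: time.} By Steps 1 and 2, for small $\kappa$ the density $\rho_x$ is close in mean to its average over a box with corner $x$ and sides $\lfloor\kappa N\rfloor$ and $\lfloor\kappa\sqrt N\rfloor$. By~\eqref{eq:mass} and~\eqref{eq:V1}, the derivative of this average in macroscopic time has mean absolute value at most $C/\kappa$. This gives~\eqref{eq:mod} for shifts in $t$.
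\end{proof}

\subsection{The limit equation}

Regard $\zeta^N$ as an element of $H^{-1}_\loc$. Apply Skorokhod's representation theorem to $(v^N,\zeta^N,v_0)$, together with the $L^2$-norms of $\zeta^N$ on an exhausting sequence of bounded sets. Along a subsequence we may then assume that, almost surely and on bounded sets, $v^N\to v$ in $L^1$, $\zeta^N\rightharpoonup\zeta$ weakly in $L^2$, and the third component converges in $L^1$. We again call its limit $v_0$.

A translation of $(v^N,\zeta^N)$ by $y'$ corresponds to a translation of $y_0$ by $y'/\sqrt N$ modulo one. This changes $v_0$ by $o(1)$ in mean. Hence the joint law of $(v,\zeta,v_0)$ is invariant under translations of $(v,\zeta)$ in $y$.

\begin{lem}\label{lem:limit}
Almost surely, $(v,\zeta)$ is a thermodynamic solution on $(0,T)\times\R^d$ and satisfies the hypotheses of Lemma~\ref{lem:trace} with initial datum $v_0$.
\end{lem}

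\begin{proof}
The integrability of $\Xi$ has been shown above. Give the site $[k,l]$ the rescaled position $(k/N,(l-Ny_0)/\sqrt N)$. Fix a small $\kappa$ and a non-negative $\phi\in C_c^\infty((0,T)\times\R^d)$. Consider all boxes $\Lambda$ with sides $\lfloor\kappa N\rfloor$ and $\lfloor\kappa\sqrt N\rfloor$. Let $\phi_\Lambda$ be the value of $\phi$ at the rescaled time and the rescaled lower corner of $\Lambda$. Multiply~\eqref{eq:ent} by $\phi_\Lambda/(|\Lambda|N^{d_*})$, sum over the boxes and integrate in time.

The weight $\varphi^N(x)=|\Lambda|^{-1}\sum_{\Lambda\ni x}\phi_\Lambda$ is an average of translates of $\phi$. As a function of the rescaled variables it converges in $C^2$ to $\varphi$, the spatial convolution of $\phi$ with the uniform density on $[0,\kappa]^d$.

Adding the sites of $\Lambda$ in order of increasing $k$ and using~\eqref{eq:LE}, we find
\begin{equation}\label{eq:add}
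\Big|H_\Lambda-\sum_{x\in\Lambda}s(\rho_x)\Big|\le C\sum_{x\in\Lambda}\sqrt{\delta_x}.
\end{equation}
Note that $\ip{V_x}{\nabla n_\Lambda}=0$ for $x\notin\partial\Lambda$. The terms with $V_x$ therefore combine, by Taylor's formula, to
\[
\frac1{|\Lambda|}\sum_\Lambda\phi_\Lambda\ip{V_x}{\nabla n_\Lambda}=\Big\langle V_x,\nabla\sum_{x'\in B_R(x)}\varphi^N(x')\eta_{x'}\Big\rangle=\frac1N\Big(\sqrt NJ_x\cdot\nabla_y\varphi^N+O(\|V_x\|_1)\Big).
\]
Drop $I^*_\Lambda\ge0$. The terms $I_\Lambda$ and $E'_\Lambda$ contribute at most $CN\Av i+C\kappa^{-1}\Av\e$ in mean, and this tends to zero. After integration by parts in time and summation by parts in $k$, we obtain from~\eqref{eq:zeta} that
\[
\int\Big[s(v^N)\partial_t\varphi+q(v^N)\partial_a\varphi+(\lambda\sqrt\chi)(v^N)\,\zeta^N\cdot\nabla_y\varphi\Big]dz\ge-o(1),
\]
where the error tends to zero in mean. The functions of $v^N$ that appear here are bounded and continuous, so we can pass to the limit. Letting $\kappa\to0$, and using a countable dense family of $\phi$, gives the inequality in~\eqref{eq:thermo}.

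The same calculation applies to~\eqref{eq:mass}, with $\phi\in C_c^\infty([0,T)\times\R^d)$. It gives the first equation in~\eqref{eq:thermo}, with the initial term $\int v^N(0)\varphi(0)$. In this term we may replace $\eta(0)$ by its averages over cubes of radius $n_N$, at a cost $O(n_N/\sqrt N)$. The site belonging to $(a,y)$, divided by $N$, is $(a,y_0+a\theta')+O(N^{-1/2})$. The assumption on the initial profile and the continuity of translations in $L^1(\T^d)$ now give $\int(v^N(0)-v_0)\varphi(0)\to0$ in mean.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\textbf{Step 1: identification of the limit.} By Theorem~\ref{thm:PDE}, the inequalities~\eqref{eq:all} hold almost surely. Take their conditional expectation given $v_0$. This is allowed because $\zeta$ has finite second moments on bounded sets, by Fatou's lemma. By translation invariance, the conditional expectations of $S(v)$, $Q(v)$ and $S'(v)j$ do not depend on $y$. The term with $j$ therefore disappears.

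Let $\pi_{t,a}$ be the conditional law of $v(t,a,y)$, averaged over $y\in[0,1]^{d-1}$. We have shown that $\partial_t\pi(S)+\partial_a\pi(Q)\le0$ for all convex $S$. Let $v^*$ be the Kruzhkov solution of $\partial_tv^*+\partial_af(v^*)=0$ with datum $v_0$. DiPerna's comparison theorem~\cite[Section 4]{DiP} states that such a Young measure satisfies
\[
\partial_t\int|b-v^*|\,\pi(db)+\partial_a\int\operatorname{sgn}(b-v^*)\,(f(b)-f(v^*))\,\pi(db)\le0
\]
in distributions on $(0,T)\times\R$. Integrate over a cone of slope $\max|f'|$. The initial term vanishes by Lemma~\ref{lem:trace} and dominated convergence. Hence $v=v^*$ almost surely.

Solving~\eqref{eq:CL} separately on each line of direction $\theta$ produces a Kruzhkov solution. By uniqueness, the one-dimensional solution with datum $u_0(a,y_0+a\theta')$ is $u(t,a,y_0+a\theta')$ for almost every $y_0$. It depends continuously on its datum in $L^1_\loc$, and the subsequence above was arbitrary. We conclude that
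\begin{equation}\label{eq:strong}
\sum_\omega p_\omega\int_0^T\big\|\rho_{\lfloor N\cdot\rfloor}(\omega,Nt)-u(t)\big\|_{L^1(\T^d)}\,dt\longrightarrow0 .
\end{equation}

\textbf{Step 2: proof of (i).} We may assume that $\varphi$ is Lipschitz. By~\eqref{eq:strong} and the first bound in~\eqref{eq:LE}, the quantity $N^{-d}\sum_x\varphi(x/N)\eta_x(Nt)$ converges to $\int\varphi\,u(t)$ in $L^1(dt\otimes\QQ^N)$.

Each jump changes this quantity by at most $CN^{-d-1}$. Under $\PP^N$, the number of jumps in a time interval of length $hN$ is dominated by a Poisson variable of mean $ChN^{d+1}$. It exceeds twice this mean with probability at most $e^{-hN^{d+1}/C}$. By the entropy inequality, the same event has vanishing probability under $\QQ^N$. Divide $[0,T]$ into intervals of a small length $h$. Since $u\in C([0,T];L^1)$, the convergence is uniform in $t$, in probability.

\textbf{Step 3: proof of (ii).} Take $\QQ^N=\PP^N$, and put $\mathsf h_N(t)=N^{-d}\RelEnt(\mu^N_{Nt}|\nu)$. The argument for~\eqref{eq:add} also applies to the whole torus, except for its last $O(\ell)$ slices, which contribute $o(N^d)$. Convexity of the entropy and~\eqref{eq:strong} then give
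\[
\int_0^T\Big(\mathsf h_N(t)-\int_{\T^d}s(u(t))\Big)_+dt\to0 .
\]
The function $\mathsf h_N$ is non-increasing, and $t\mapsto\int s(u(t))$ is continuous. Hence $\limsup\mathsf h_N(t)\le\int s(u(t))$ for every $t\in(0,T]$. On the other hand, (i) gives
\[
0\le N^{-d}\RelEnt(\mu^N_{Nt}|\nu^N_\varrho)=\mathsf h_N(t)-\int_{\T^d}\big[s(\varrho)+\lambda(\varrho)(u(t)-\varrho)\big]+o(1).
\]
The supremum of the last integral over $\varrho$ is $\int s(u(t))$. Thus $\mathsf h_N(t)\to\int s(u(t))$, and the same display gives (ii).

\textbf{Step 4: proof of (iii).} If (iii) fails, then $-\log\PP^N(\mathcal E_N)=o(N^d)$ along a subsequence. Along it, $\QQ^N=\PP^N(\cdot|\mathcal E_N)$ is an approximate solution with the same initial configurations. But $\QQ^N(\mathcal E_N)=1$, which contradicts (i). \qed

\section{Conclusion and discussion}\label{sec:disc}

For the lattice gases considered here, the entropy balance of the jump process determines the Euler limit for all times. Approximate solutions are needed even to treat the exact dynamics, since they arise from the conditioning. We close with the limits of the result.

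\medskip
\textbf{Other invariant measures.} The product structure is used in the exchange estimates and in Lemma~\ref{lem:split}, where it makes every neutral function the divergence of a local flow. We have not treated interacting Gibbs measures or unbounded occupation numbers.

\medskip
\textbf{Dimension and flux.} The conditioning needs a scale $\ell$ with $N^{1/(d+1)}\ll\ell\ll N^{1/2}$, which is why we assume $d\ge2$. Fluxes that are not convex multiples of a fixed vector would, by Remark~\ref{rem:L4}, require information about microscopic shocks beyond the second law.

\medskip
\textbf{Rates and large deviations.} Our compactness arguments give neither a rate of convergence nor the exponent in Theorem~\ref{thm:main}(iii). The anisotropic equation~\eqref{eq:thermo} suggests that a rate functional at speed $N^d$ should combine the Jensen--Varadhan cost of non-entropic shocks with a cost for transversal currents at scale $\sqrt N$. We do not identify such a functional here.

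\appendix
\section{Proof of Lemma~\ref{lem:1D}}\label{app}

We follow~\cite{DOW04}. Extend $f$ to a smooth, uniformly convex function on $\R$. There is a Lipschitz function $W$ with $W_a=v$ and $W_t=-f(v)$. By Jensen's inequality its mollifications are subsolutions of $W_t+f(W_a)=0$. Hence $W$ is a viscosity subsolution.

Let $\phi$ be smooth, and let $W-\phi$ have a strict local minimum, equal to zero, at $z_0$. For small $\kappa$, the function $\varphi_\kappa=(\kappa-W+\phi)_+$, restricted to a neighbourhood of $z_0$, is Lipschitz with compact support. The sets $\{\varphi_\kappa>0\}$ shrink to $z_0$ as $\kappa\to0$. Let $\pi$ be a subsequential limit of the distributions of $v$ on these sets. From $\int\nabla\varphi_\kappa=0$ we obtain
\[
(\phi_t,\phi_a)(z_0)=\big(-\pi(f),\ \pi(\mathrm{id})\big).
\]
The entropy inequality gives $\int(s(v),q(v))\cdot\nabla\varphi_\kappa\ge0$. In the limit this becomes
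\[
\pi(\mathrm{id}\cdot q-fs)\le\pi(\mathrm{id})\,\pi(q)-\pi(f)\,\pi(s),
\]
that is, $\iint\Upsilon\,d\pi\,d\pi\le0$. By~\eqref{eq:Ups}, $\pi$ is a Dirac mass. Therefore $\phi_t+f(\phi_a)=0$ at $z_0$, and $W$ is a viscosity solution.

Lipschitz viscosity solutions are determined by their initial data~\cite{CL}, and for convex $f$ they are given by the Hopf--Lax formula. The derivative of that formula, started at time $t_0$, is the Kruzhkov solution and satisfies Oleinik's bound $\partial_av\le C/(t-t_0)$; see~\cite[Chapters 3, 10 and 11]{Ev}. This proves the entropy inequalities and (b). In case (a), letting $t_0\to-\infty$ gives $\partial_av\le0$. The same applies to $v(-t,-a)$. So $\partial_av=0$, and then $\partial_tv=0$. \qed

\end{document}
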